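# Junctions that are not crossings, and the classification of four-end solutions, for the planar Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\Delta u=u^3-u$ has finite Morse index solutions in $\mathbb R^2$ whose blow-down contains no straight line. In fact, every balanced set of six directions near the regular one is realized. So the Liu–Wei tangent cone theorem for the sine-Gordon equation fails for the standard potential. We also prove that, for every double-well potential, four-end solutions are classified by their critical value. They are not in general classified by their angle. This answers a question of Gui negatively and disproves a conjecture of Kowalczyk, Liu and Pacard. The proofs use Modica's function and the direction of the gradient as global coordinates.

## 1. Introduction

A *double-well potential* is a function $F\in C^\infty[-1,1]$ with
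$$F(\pm1)=F'(\pm1)=0,\quad F''(\pm1)>0,\quad F''(0)<0,\quad tF'(t)<0\ \text{ for }0<|t|<1 .$$
The *standard* potential is $\frac14(1-t^2)^2$, and the *sine-Gordon* potential is $W(t)=\frac14\cos^2(\pi t/2)$. We study
$$\Delta u=F'(u),\qquad |u|<1\quad\text{in }\mathbb R^2 .$$
Let $g$ be the increasing heteroclinic with $g(0)=0$, and let $\mathbf e=\int g'^2=\int_{-1}^1\sqrt{2F}$.

The Morse index $\operatorname{ind}u$ is the index of $Q_u(\phi)=\int|\nabla\phi|^2+F''(u)\phi^2$ on $C_c^\infty(\mathbb R^2)$. A *Jacobi field* is a solution of $\Delta\phi=F''(u)\phi$. We write $\operatorname{nul}u$ for the dimension of the space of bounded Jacobi fields.

Let $\lambda$ be a set of $2k$ half-lines with distinct directions $\nu_1,\dots,\nu_{2k}$. Let $u_\lambda$ be obtained by patching copies of $g$ along them, with alternating orientations, as in [DKP]. A solution has *$2k$ ends* if $u-u_\lambda\to0$ at infinity for some $\lambda$. Its directions are then *balanced*: $\sum\nu_j=0$.

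Gui [G2] proposed to classify finite index solutions by their balanced configurations of directions. He asked in particular whether a four-end solution is determined by its angle.

### Previous results

Wang and Wei [WW] proved that finite index solutions have finitely many ends. The known examples with $k\ge3$ are the dihedral saddles [ACM] and the solutions obtained by gluing [DKPW, KLPW]. Their ends are opposite in pairs, either exactly or up to a small error.

For the sine-Gordon potential, Liu and Wei [LW] used integrability to classify all $2k$-end solutions. The ends are always opposite in pairs, and the index is $k(k-1)/2$. The first of these facts is the key to the theorem of Chodosh and Mantoulidis [CM] that the widths of a surface are attained by closed geodesics rather than by geodesic nets.

For other potentials, [LW] lists nondegeneracy and the value of the index as open problems. The known general bound is $\operatorname{ind}u\ge k-1$ [Ma]. To my knowledge, no finite index solution whose ends fail to be opposite in pairs was known for any double-well potential.

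For four ends, Gui [G2] proved that after a rigid motion the solution is *normalized*: it is even in $x$ and in $y$, with $u_x>0$ for $x>0$ and $u_y<0$ for $y>0$. Its end in the first quadrant makes an angle $\beta\in(0,\pi/2)$ with the $x$-axis. For even $F$, Kowalczyk, Liu and Pacard [KLP1, KLP2] proved that normalized solutions form a single curve on which $\beta$ takes every value. They conjectured that $\beta$ is a diffeomorphism on this curve [KLP1, §2].

### New results

Let $U_k$ be the dihedral saddle of the standard equation. It is positive in the sector $\{|\arg z|<\pi/2k\}$ and odd across the sides of that sector.

**Theorem A.** *For the standard potential, $\operatorname{ind}U_3=3$, and the bounded Jacobi fields of $U_3$ are spanned by $\partial_xU_3$ and $\partial_yU_3$. Every balanced sextuple of directions close enough to that of $U_3$ is realized by a six-end solution of finite Morse index. The directions and two translation parameters are local coordinates on the moduli space near $U_3$.*

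In particular, for small $\varepsilon\neq0$ there is a solution with ends at the angles
$$\frac\pi6+\frac{j\pi}3+(-1)^j\varepsilon,\qquad j=1,\dots,6 .$$
No two of these directions are opposite. The rescalings $u(Rz)$ have bounded index and bounded normalized energy in the unit disc. Their interfaces converge to a geodesic net that is not a union of geodesics crossing the disc.

**Theorem B.** *Let $F$ be any double-well potential, not necessarily even. For each $c\in(-1,1)$ there is exactly one normalized four-end solution $u_c$ with $u_c(0)=c$. Thus a four-end solution is determined up to rigid motion by its value at its unique critical point. The solution $u_c\in C^\infty_{\rm loc}$ and its angle $\beta(c)$ depend continuously on $c$. Moreover $\beta(c)\to\pi/2$ as $c\to-1$, and $\beta(c)\to0$ as $c\to1$.*

**Theorem C.** *There are an even, real-analytic double-well potential and a number $c_*\in(0,1)$ such that $\beta(-c_*)=\beta(0)=\beta(c_*)=\pi/4$.*

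So uniqueness for a given angle is false in the classes of potentials considered in [G2] and [KLP1]. I do not decide whether $\beta$ is injective for the standard potential. Theorem C shows that a proof would have to use special properties of that potential.

## 2. Quoted results

**(Q1)** [Mo, CGS] Every solution satisfies $|\nabla u|^2\le2F(u)$. If equality holds at one point, then $u=g(e\cdot z+b)$ for a unit vector $e$.

**(Q2)** [G2, Prop. 2.2] For nonconstant solutions, $1-u^2+|\nabla u|\le C\exp(-C^{-1}\operatorname{dist}(z,\{u=0\}))$, where $C$ depends only on $F$.

**(Q3)** [G1, G2, KLP1] The tensor $T=(F(u)+\frac12|\nabla u|^2)I-\nabla u\otimes\nabla u$ is divergence free. Consider a sector whose sides do not point in an end direction. For a constant vector $X$, the flux of $TX$ into the sector is $\mathbf e\sum X\cdot\nu_j$, summed over the ends that eventually lie in it. If $F$ is even, the same holds for rotation fields $X$, with $X\cdot\nu_j$ evaluated on the $j$-th half-line.

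**(Q4)** [G2, Thms. 1.1 and 4.2] Every four-end solution is normalized after a rigid motion. A solution that is even in $x$ and $y$, with $u_x>0$ for $x>0$, is a normalized four-end solution.

**(Q5)** Let $F$ be even. Let $\mathcal M_{2k}$ be the set of solutions with $u-u_\lambda\in H^2(\mathbb R^2)$ for some $\lambda$, topologized by the pair $(\lambda,u-u_\lambda)$. Its elements have finite index [KLP1, Thm. 2.8]. If $u\in\mathcal M_{2k}$ has no nonzero Jacobi field in $L^2$, then $\mathcal M_{2k}$ is a $2k$-dimensional manifold near $u$ [DKP, Thm. 2.2].

**(Q6)** [LW] Every $2k$-end solution for the potential $W$ has index $k(k-1)/2$.

**(Q7)** [GG] The bounded Jacobi fields of $g(x)$ on $\mathbb R^2$ are the multiples of $g'(x)$.

We fix logarithmic cutoffs $\chi_n\in C_c^\infty(\mathbb R^2\setminus\{0\})$ with $0\le\chi_n\le1$ and $\int|\nabla\chi_n|^2\to0$. They are eventually equal to $1$ on each compact subset of $\mathbb R^2\setminus\{0\}$. For a bounded Jacobi field $\phi$, integration by parts gives
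$$Q_u(\chi_n\phi)=\int\phi^2|\nabla\chi_n|^2\to0. \tag{2.1}$$
The same holds for the restriction of $\phi$ to a union of its nodal domains.

## 3. Hodograph coordinates

For a solution $u$, put
$$q=|\nabla u|,\qquad H=F(u)-\tfrac12q^2,\qquad u_x-iu_y=qe^{i\vartheta}.$$
The equation gives $H_x=u_xu_{yy}-u_yu_{xy}$ and $H_y=u_yu_{xx}-u_xu_{xy}$. Hence, where $q>0$,
$$H_x=-q^2\vartheta_y,\qquad H_y=q^2\vartheta_x . \tag{3.1}$$
In particular $\operatorname{div}(q^{-2}\nabla H)=0$. Here $H$ is Modica's function, and the conjugate equation $\operatorname{div}(q^2\nabla\vartheta)=0$ was used by Farina [Fa].

**Lemma 1.** *Suppose that $0$ is the only critical point of $u$ and that $H\to0$ at infinity. Let $H_0=F(u(0))$, and let $2\pi d$ be the increment of $\vartheta$ around $0$. Then*
$$(H,\vartheta):\mathbb R^2\setminus\{0\}\to(0,H_0)\times\mathbb R/2\pi d\,\mathbb Z$$
*is a diffeomorphism.*

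*Proof.* The strong maximum principle gives $0<H<H_0$ away from $0$. Fix $t\in(0,H_0)$. By the maximum principle, each component of $\{H>t\}$ contains $0$, and each component of $\{H<t\}$ is unbounded. Since $H\to0$ at infinity, both sets are connected.

Suppose $z_0\ne0$ is a critical point of $H$ at level $t$. By unique continuation, $H-t$ has a first nonzero Taylor polynomial at $z_0$. It is harmonic of degree at least two. So there are four short segments from $z_0$ on which $H-t$ alternates in sign. Joining the two positive segments inside $\{H>t\}$ gives a Jordan curve that separates the two negative ones. This contradicts the connectedness of $\{H<t\}$.

Thus $H$ is a proper submersion of the punctured plane onto $(0,H_0)$, and each fibre is one circle around $0$. By (3.1), $\nabla\vartheta$ is nonzero and tangent to these circles. The lemma follows. ∎

We now regard $u$ and $q$ as functions of $(H,\vartheta)$. The limit $H\to H_0$ corresponds to $z\to0$, and $H\to0$ corresponds to $z\to\infty$.

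Let $J=q^2|\nabla\vartheta|^2>0$. By (3.1), $dH\,d\vartheta=J\,dx\,dy$, and for any function $f$,
$$|\nabla f|^2=J\,(q^{-2}f_\vartheta^2+q^2f_H^2),\qquad \Delta f=J\,[(q^{-2}f_\vartheta)_\vartheta+(q^2f_H)_H]. \tag{3.2}$$

### The second variation

Since $qe^{i\vartheta}$ is a Jacobi field, $\Delta q=(F''(u)+|\nabla\vartheta|^2)q$. For $\zeta\in C_c^\infty(\mathbb R^2\setminus\{0\})$ this gives the Sternberg–Zumbrun identity [SZ],
$$Q_u(q\zeta)=\int q^2\big(|\nabla\zeta|^2-|\nabla\vartheta|^2\zeta^2\big).$$
In the new coordinates it reads
$$Q_u(q\zeta)=\iint\big(\zeta_\vartheta^2-\zeta^2+q^4\zeta_H^2\big)\,dH\,d\vartheta . \tag{3.3}$$
The solution enters only through $q^4$, and the form is monotone in that coefficient. Also, if $q\zeta$ is a Jacobi field, then
$$\zeta_{\vartheta\vartheta}+\zeta+(q^4\zeta_H)_H=0. \tag{3.4}$$

### The nonlinear equation

Let $P$ be a double-well potential. Call a smooth function $v(H,\vartheta)$ *admissible* if $|v|<1$ and $P(v)>H>0$. Then $P>H$ between $0$ and $v$, so we may define
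$$p=\sqrt{2(P(v)-H)},\qquad S[v]=\int_0^v\big(2(P(t)-H)\big)^{1/2}dt,\qquad R[v]=\int_0^v\big(2(P(t)-H)\big)^{-3/2}dt,$$
$$\mathcal N_P[v]=R[v]_{\vartheta\vartheta}+R[v]+S[v]_{HH}.$$
Differentiation gives $R[v]_\vartheta=p^{-3}v_\vartheta$ and $S[v]_{HH}=(pv_H)_H-v_H/p-R[v]$. Using $pp_\vartheta=P'(v)v_\vartheta$ and $pp_H=P'(v)v_H-1$, we obtain
$$p\,\mathcal N_P[v]=(p^{-2}v_\vartheta)_\vartheta+(p^2v_H)_H-P'(v)\,(p^{-4}v_\vartheta^2+v_H^2), \tag{3.5}$$
or equivalently
$$p^3\mathcal N_P[v]=v_{\vartheta\vartheta}+p^4v_{HH}-2p^2v_H+P'(v)\,(p^2v_H^2-3p^{-2}v_\vartheta^2). \tag{3.6}$$

**Lemma 2.** *Let $u$ be as in Lemma 1, and suppose $F=P\circ\varphi$ with $\varphi$ smooth. Then*
$$\mathcal N_P[\varphi(u)]=q\,\varphi''(u)/J .$$
*In particular $\mathcal N_F[u]=0$.*

*Proof.* For $v=\varphi(u)$ we have $p=q$. By (3.2) and (3.5),
$$Jq\,\mathcal N_P[v]=\Delta v-P'(v)\,|\nabla v|^2/q^2 .$$
Here $\Delta v=\varphi'F'+\varphi''q^2$, and the last term equals $P'(v)\varphi'^2=F'\varphi'$. ∎

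For admissible $v_1,v_2$, put $s=S[v_1]-S[v_2]$. It has the sign of $v_1-v_2$, and $|s|\le C|v_1-v_2|$. We can write
$$R[v_1]-R[v_2]=as,\qquad a=\int_0^1p_\tau^{-3}\,d\tau\Big/\int_0^1p_\tau\,d\tau,$$
where $p_\tau$ is the function $p$ for $\tau v_1+(1-\tau)v_2$. The coefficient $a$ is smooth and positive, and
$$\mathcal N_P[v_1]-\mathcal N_P[v_2]=(as)_{\vartheta\vartheta}+as+s_{HH}. \tag{3.7}$$

**Lemma 3 (maximum principle).** *Let $I$ be a closed interval of length at most $\pi$. Let $v_1,v_2$ be admissible on $(0,H_0)\times I$, with $\mathcal N_P[v_1]\ge\mathcal N_P[v_2]$. Let $D$ be a union of components of $\{v_1>v_2\}$ that does not meet $(0,H_0)\times\partial I$. Suppose that $(v_1-v_2)1_D\to0$ for almost every $\vartheta$, both as $H\to0$ and as $H\to H_0$. Then $D$ is empty.*

*Proof.* We may take $I=[-\omega,\omega]$. Put $\mu=\pi/2\omega\ge1$. The function $f=s1_D$ is nonnegative and locally Lipschitz, and it vanishes on the two sides. By Kato's inequality it is a weak subsolution of the elliptic operator in (3.7).

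Test with $\psi(H)\cos\mu\vartheta$, where $0\le\psi\in C_c^\infty(0,H_0)$. Both $f$ and the test function vanish on the sides, so there are no boundary terms, and
$$\iint f\,\psi''\cos\mu\vartheta\ \ge\ (\mu^2-1)\iint af\,\psi\cos\mu\vartheta\ \ge\ 0 .$$
Hence $m(H)=\int_If\cos\mu\vartheta\,d\vartheta$ is convex and nonnegative. By bounded convergence it tends to $0$ at both endpoints. So $m\equiv0$. ∎

## 4. Index and nullity of the dihedral saddles

In this section and the next, $F$ is the standard potential. Both $P=F$ and $P=W$ are even, have $P(0)=\frac14$, and satisfy
$$P''(t)>P'(t)/t\qquad\text{for }0<t\le1. \tag{4.1}$$

Fix $k\ge2$, and put $\Sigma=\{|\arg z|<\pi/2k\}$ and $\omega=\frac\pi2-\frac\pi{2k}$. For either potential there is a solution that is positive in $\Sigma$ and odd across its sides [DFP, ACM]. To obtain it, solve the Dirichlet problem in $\Sigma$ between a small compactly supported subsolution and the supersolution $1$, and reflect.

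**Lemma 4.** *Such a solution $u$ belongs to $\mathcal M_{2k}$ and satisfies the hypotheses of Lemma 1, with $H_0=\frac14$ and $d=k-1$. The sector $\Sigma$ corresponds to $\{|\vartheta|<\omega\}$. For each $|\vartheta|<\omega$ we have $u(H,\vartheta)\to1$ as $H\to0$.*

*Proof.* *Monotonicity.* Let $e_\pm$ be the directions of the sides of $\Sigma$, and let $\phi=\partial_{e_\pm}u$. Then $\phi\ge0$ on $\partial\Sigma$. The function $u$ is a positive solution of $\Delta u=(P'(u)/u)\,u$ in $\Sigma$. Therefore
$$Q_u(\xi)\ge\int\big(P''(u)-P'(u)/u\big)\xi^2$$
for compactly supported $\xi\in H_0^1(\Sigma)$. Take $\xi=\chi_n\phi^-1_\Sigma$. Then (2.1) and (4.1) give $\phi\ge0$, and hence $\phi>0$, in $\Sigma$.

So $q>0$ and $|\vartheta|<\omega$ in $\Sigma$. On the two open sides, Hopf's lemma gives $q>0$ and $\vartheta=\pm\omega$. By reflection, $0$ is the only critical point, and $\vartheta$ increases by $4k\omega=2\pi(k-1)$ around it.

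*Asymptotics.* In the upper half of $\Sigma$, let $t=z\cdot e_+$ and let $r$ be the distance to the upper side. By monotonicity and (Q2), $u\to g(r)$ uniformly as $t\to\infty$. Thus $f=u-g(r)$ solves $\Delta f=(P''(g(r))+o(1))f$.

For small $\epsilon>0$, the function $\psi=g+g'-\epsilon$ lies between two positive constants on $[0,\infty)$. By (4.1) and $P''(0)<0$,
$$\psi''-P''(g)\psi=P'(g)-gP''(g)+\epsilon P''(g)\le-\epsilon'<0 .$$
So for small $\mu>0$ and large $t$, both $\psi(r)$ and $e^{-\mu t}\psi(r)$ are supersolutions of the equation for $f$. The function $f$ vanishes on the side and decays exponentially on the bisector. The maximum principle gives $|f|\le Ce^{-\mu t}$.

Elliptic estimates now give $u\in\mathcal M_{2k}$ and $H\to0$ at infinity, so Lemma 1 applies. Each of the $2k$ sectors maps into its own strip of width $2\omega$, and hence onto it.

Finally, consider a sequence tending to infinity in $\Sigma$ on which $u$ stays away from $1$. It stays at bounded distance from $\partial\Sigma$, so $|\vartheta|\to\omega$ along it. This proves the last assertion. ∎

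Let $u=U_k$, and let $u_*$ be the corresponding sine-Gordon saddle. Their gradient lengths $q$ and $q_*$ are functions on the same cylinder $(0,\frac14)\times\mathbb R/2\pi(k-1)\mathbb Z$.

**Lemma 5.** *We have $q>q_*$, except on the lines $\vartheta\in\omega+2\omega\mathbb Z$, where $q=q_*$.*

*Proof.* Let $\varphi(t)=\frac4\pi\arcsin(t/\sqrt2)$. Then $\cos(\pi\varphi/2)=1-t^2$, so $F=W\circ\varphi$. Also $\varphi(1)=1$, and $\varphi''>0$ on $(0,1)$.

Put $v=\varphi(u)$. By Lemma 2,
$$\mathcal N_W[v]>0=\mathcal N_W[u_*]\qquad\text{for }|\vartheta|<\omega .$$
Both $v$ and $u_*$ vanish at $\vartheta=\pm\omega$. Both tend to $0$ as $H\to\frac14$, and to $1$ as $H\to0$. Lemma 3 gives $v\le u_*$. At an interior touching point, (3.6) would give $\mathcal N_W[v]\le\mathcal N_W[u_*]$. So $0<v<u_*$ in the open strip, and there
$$q^2=2(W(v)-H)>2(W(u_*)-H)=q_*^2 .$$
Both $q$ and $q_*$ are even across the lines $\vartheta\in\omega+2\omega\mathbb Z$, so the inequality holds in every strip. ∎

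**Proposition 6.** *For every $k\ge2$,*
$$2k-3\ \le\ \operatorname{ind}U_k\ \le\ \operatorname{ind}U_k+\operatorname{nul}U_k-2\ \le\ \tfrac12k(k-1).$$

*Proof.* *Lower bound.* Consider the real trigonometric polynomials $\eta(\vartheta)$ with frequencies $j/(k-1)$, $|j|\le k-2$. They form a space of dimension $2k-3$. They are bounded, and $\int q^2|\nabla\eta|^2\,dx\,dy=\iint\eta_\vartheta^2<\infty$. Since $\int q^2|\nabla\chi_n|^2\to0$,
$$Q_u(q\chi_n\eta)\to\iint(\eta_\vartheta^2-\eta^2).$$
The limit form is negative definite, because all the frequencies are less than $1$ in absolute value. This proves the first inequality. The second holds because $u_x$ and $u_y$ are independent bounded Jacobi fields.

*Upper bound.* Let $E\subset C_c^\infty(\mathbb R^2\setminus\{0\})$ be a finite-dimensional space on which $\eta\mapsto Q_u(q\eta)$ is negative definite. Since a point has zero capacity, we may take $\dim E=\operatorname{ind}u$.

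Let $Z$ be a finite-dimensional space of functions $\zeta$ such that $qZ$ consists of bounded Jacobi fields and meets $\operatorname{span}(u_x,u_y)$ only in $0$. If $\zeta\in Z$ and $\zeta_H\equiv0$, then (3.4) gives $\zeta\in\operatorname{span}(\cos\vartheta,\sin\vartheta)$, so $\zeta=0$. By Lemma 5 there is therefore a compact subset $K$ of the cylinder such that $\iint_K(q^4-q_*^4)\zeta_H^2$ is positive definite on $Z$.

For $(\eta,\zeta)\in E\times Z$, regard $f_n=\eta+\chi_n\zeta$ as a compactly supported function on the cylinder. Transfer it to the plane by the coordinates of $u_*$. For large $n$, $\chi_n=1$ on the supports of all elements of $E$, so the cross term $Q_u(q\eta,\chi_nq\zeta)$ vanishes. Applying (3.3) to both solutions gives
$$Q_{u_*}(q_*f_n)\le Q_u(q\eta)+Q_u(\chi_nq\zeta)-\iint_K(q^4-q_*^4)(\eta_H+\zeta_H)^2 .$$
The middle term tends to $0$ by (2.1). The other two terms are nonpositive, and they both vanish only if $\eta=\zeta=0$. So for large $n$ the left side is negative definite on $E\times Z$. By (Q6), $\dim E+\dim Z\le k(k-1)/2$. ∎

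The outer bounds coincide for $k=2$ and $k=3$. For $k=2$ this recovers results of Schatzman [Sc] and Kowalczyk–Liu [KL]. For $k=3$ it gives
$$\operatorname{ind}U_3=3,\qquad\operatorname{nul}U_3=2 .$$
By contrast, the six-end sine-Gordon saddle has nullity $3$ [LW].

## 5. Proof of Theorem A

Write $U=U_3$. No nonzero combination of $U_x$ and $U_y$ decays along all six ends. So $U$ has no nonzero Jacobi field in $L^2$, and by (Q5), $\mathcal M_6$ is a six-dimensional manifold near $U$.

The set $\mathcal B\subset(S^1)^6$ of balanced sextuples is a four-dimensional manifold near the regular one, because the vectors $\nu_j^\perp$ span $\mathbb R^2$. Consider the continuous map
$$\Psi(v)=\Big(\nu_1(v),\dots,\nu_6(v);\ \int_{B_1}(v-U)\nabla U\Big)\in\mathcal B\times\mathbb R^2 .$$
We show that $\Psi$ is injective near $U$. Invariance of domain then makes it a local homeomorphism, which proves the theorem.

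Suppose $v_n\ne\tilde v_n$ both converge to $U$ in $\mathcal M_6$, with $\Psi(v_n)=\Psi(\tilde v_n)$. Put
$$\epsilon_n=\|v_n-\tilde v_n\|_\infty,\qquad\phi_n=(v_n-\tilde v_n)/\epsilon_n .$$
The $\phi_n$ solve linear equations with bounded coefficients, so they are bounded in $C^{1,1/2}(\mathbb R^2)$. Any local limit is a bounded Jacobi field of $U$ that is orthogonal on $B_1$ to $U_x$ and $U_y$. Since $\operatorname{nul}U=2$, we get $\phi_n\to0$ in $C^1_{\rm loc}$.

Choose $z_n$ with $|\phi_n(z_n)|\ge\frac12$. Then $|z_n|\to\infty$. Convergence in $\mathcal M_6$ implies that $v_n$ and $\tilde v_n$ approach their models $u_\lambda$ at infinity, uniformly in $n$. Their half-lines are parallel, with offsets differing by $o(1)$. So along a subsequence, $v_n(z_n+\cdot)$ and $\tilde v_n(z_n+\cdot)$ have a common limit, which is $\pm1$ or a heteroclinic. The functions $\phi_n(z_n+\cdot)$ converge to a nonzero bounded Jacobi field of this limit.

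The constants $\pm1$ have no such field. So $z_n$ stays at bounded distance from one end of $v_n$, say the $j$-th. By (Q7), the limiting field is $\alpha g'$ with $\alpha\ne0$.

For $b=0$ and for $b=z_n$, consider the sector with vertex $b$, axis direction $\nu_j(U)$ and half-opening $\pi/6$. It contains only the $j$-th end. Let $\mathcal F_n(b)$ be the flux into this sector of
$$\epsilon_n^{-1}\big(T[v_n]-T[\tilde v_n]\big)(z-b)^\perp .$$
By (Q3), $\mathcal F_n(b)$ is $\mathbf e/\epsilon_n$ times the signed distance between the two parallel $j$-th half-lines. Hence
$$\mathcal F_n(0)=\mathcal F_n(z_n).$$

By (Q2), the integrand on the sides of either sector is bounded by $Ce^{-|z-b|/C}(|\phi_n|+|\nabla\phi_n|)$, uniformly in $n$. Dominated convergence gives $\mathcal F_n(0)\to0$. It also shows that $\mathcal F_n(z_n)$ converges to the variation of the flux of the heteroclinic in the direction $\alpha g'$. This variation is an infinitesimal translation, so the limit is $\pm\alpha\mathbf e\neq0$. This is a contradiction. ∎

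## 6. Proof of Theorem B

Now $F$ is any double-well potential.

A normalized four-end solution satisfies the hypotheses of Lemma 1 with $d=1$. The closed first quadrant minus the origin corresponds to $(0,H_0)\times[0,\pi/2]$. The function $u(H,\vartheta)$ is even about $\vartheta=0$ and about $\vartheta=\pi/2$.

If a sequence tends to infinity in the quadrant while $|u|$ stays away from $1$, then $\vartheta\to\pi/2-\beta$ along it. Since $u\to1$ on the $x$-axis and $u\to-1$ on the $y$-axis,
$$\lim_{H\to0}u(H,\vartheta)=\begin{cases}1,&0\le\vartheta<\frac\pi2-\beta,\\-1,&\frac\pi2-\beta<\vartheta\le\frac\pi2.\end{cases} \tag{6.1}$$

We will use the following consequence of Lemma 3.

**(R)** *Let $v_1,v_2$ be normalized solutions, both defined on $(0,H_0)\times[0,\pi/2]$. Let $D$ be a component of $\{v_1>v_2\}$ there. If $(v_1-v_2)1_D\to0$ almost everywhere as $H\to0$ and as $H\to H_0$, then $D$ meets both sides $\vartheta=0$ and $\vartheta=\pi/2$.*

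Indeed, if $D$ misses one side, reflect across the other side and apply Lemma 3 on an interval of length $\pi$.

### Uniqueness

Suppose $u_1\not\equiv u_2$ are normalized, with $u_1(0)=u_2(0)=c$ and $\beta_1\le\beta_2$. Both are defined on the same cylinder, with $H_0=F(c)$, and both tend to $c$ as $H\to H_0$.

*Step 1. There are $\vartheta_\pm\in(0,\pi/2)$ such that $\pm(u_1-u_2)(H,\vartheta_\pm)>0$ for all $H$ near $H_0$.*

By symmetry and Hopf's lemma, $A_i=D^2u_i(0)=\operatorname{diag}(\alpha_i,-\gamma_i)$ with $\alpha_i,\gamma_i>0$. The equation gives $\alpha_i-\gamma_i=F'(c)$. For small $\xi\in\mathbb R^2$, let $z_i$ be the point near $0$ with $\nabla u_i(z_i)=\xi$, and put $V_i(\xi)=u_i(z_i)$.

The difference $u_1-u_2$ solves a linear elliptic equation in the plane. So its first nonzero Taylor polynomial $h$ at $0$ is harmonic. By symmetry, $h=C\operatorname{Re}z^n$ with $n\ge2$ even.

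If $n=2$, then $\alpha_1-\alpha_2=\gamma_1-\gamma_2\ne0$. So $A_1^{-1}-A_2^{-1}$ is indefinite, and
$$V_1-V_2=\tfrac12\,\xi\cdot(A_1^{-1}-A_2^{-1})\xi+o(|\xi|^2).$$

If $n>2$, then $A_1=A_2=A$ and $z_2-z_1=A^{-1}\nabla h(z_1)+o(|\xi|^{n-1})$. Hence
$$V_1-V_2=h(z_1)-z_1\cdot\nabla h(z_1)+o(|\xi|^n)=(1-n)\,h(A^{-1}\xi)+o(|\xi|^n).$$

In both cases there are $\vartheta_\pm\in(0,\pi/2)$ such that $\pm(V_1-V_2)>0$ near $0$ on the ray with direction $(\cos\vartheta_\pm,-\sin\vartheta_\pm)$.

It remains to compare the solutions at equal $H$ instead of at equal gradient. Fix $\vartheta$, and put $e=(\cos\vartheta,-\sin\vartheta)$ and $f_i(t)=V_i(\sqrt{2t}\,e)$. Then $f_i'(t)\to e\cdot A_i^{-1}e$ as $t\to0$. At the point $(H,\vartheta)$, let $t_i=q_i^2/2$ and $\delta=u_1-u_2=f_1(t_1)-f_2(t_2)$. As $H\to H_0$,
$$t_1-t_2=F(u_1)-F(u_2)=(F'(c)+o(1))\,\delta .$$
Therefore
$$f_1(t_1)-f_2(t_1)=\big(1-F'(c)\,e\cdot A_2^{-1}e+o(1)\big)\delta=\Big(\frac{\gamma_2}{\alpha_2}\cos^2\vartheta+\frac{\alpha_2}{\gamma_2}\sin^2\vartheta+o(1)\Big)\delta .$$
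The factor is positive, so the two comparisons have the same sign. This proves Step 1.

*Step 2.* Let $D_\pm$ be the component of $\{\pm(u_1-u_2)>0\}$ in $(0,H_0)\times[0,\pi/2]$ that contains the segment found in Step 1. By (6.1) and $\beta_1\le\beta_2$, we have $(u_2-u_1)^+\to0$ almost everywhere as $H\to0$. So $D_-$ meets both sides, by (R).

Suppose $\vartheta_+<\vartheta_-$. In the other case, exchange the roles of the two sides. Take a simple arc in $D_-$ from the boundary point $(H_0,\vartheta_-)$ to the side $\vartheta=0$, lying in the open rectangle except for its endpoints. It cuts off a region containing the corner $(H_0,0)$. This region contains the segment at $\vartheta_+$, and hence all of $D_+$.

So $D_+$ stays away from $H=0$ and misses the side $\vartheta=\pi/2$. This contradicts (R), and uniqueness is proved.

### Compactness

Let $u_n$ be solutions on centred rectangles exhausting $\mathbb R^2$, or on $\mathbb R^2$ itself. Assume they are even in $x$ and $y$, with $\partial_xu_n>0$ for $x>0$, $\partial_yu_n\le0$ for $y>0$, and $u_n(0)\to c\in(-1,1)$. We claim that every subsequential limit $u$ is a normalized four-end solution.

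By (Q4) and the strong maximum principle, it suffices to exclude $u_x\equiv0$. In that case $u=u(y)$ is monotone for $y>0$. Its limit $\bar u$ satisfies $F'(\bar u)=0$, and conservation of energy gives $F(\bar u)=F(c)>0$. Hence $\bar u=c=0$ and $u\equiv0$.

But $u_n$ is stable in $\{x>0\}$, because $\partial_xu_n>0$ there. So $u$ is stable in a half-plane. This is false for $u\equiv0$, since $F''(0)<0$. The claim follows.

### Existence

On $\Omega_L=(-L_1,L_1)\times(-L_2,L_2)$, impose $u=1$ on the vertical sides and $u=-1$ on the horizontal sides. Let $\mathcal K$ be the set of functions with values in $[-1,1]$ that are even in both variables, nondecreasing in $|x|$ and nonincreasing in $|y|$. After rescaling to a fixed square, $\mathcal K$ is a compact convex subset of $L^2$.

Fix $M>\max|F''|$. For $u\in\mathcal K$, let $w=\mathcal T_Lu$ be the bounded solution of
$$(M-\Delta)w=Mu-F'(u)$$
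with these boundary values. Then $|w|\le1$, and $w$ is even. For $0<l<L_1$, the maximum principle on $\{x>l\}$ gives $w(x,y)\ge w(2l-x,y)$. The same argument in $y$ shows that $w\in\mathcal K$. Both $w\in L^2$ and $w(0)$ depend continuously on $(L,u)$.

Fix $L_1=\ell$ and let $L_2\to\infty$. We claim that fixed points of $\mathcal T_L$ satisfy $u(0)\to1$. Any limit is a solution in the strip $|x|<\ell$. As $y\to\infty$ it decreases to an even solution $w(x)$ with $w(\pm\ell)=1$. Conservation of energy gives $F(w(0))=-\frac12w'(\ell)^2$. So $w'(\ell)=0$ and $w\equiv1$, which proves the claim. Likewise, $u(0)\to-1$ when $L_2=\ell$ and $L_1\to\infty$.

Given $c$ and $\ell$, choose $\ell'>\ell$ so that all fixed points have $u(0)>c$ when $L=(\ell,\ell')$, and $u(0)<c$ when $L=(\ell',\ell)$. Let $L(\tau)$, $0\le\tau\le1$, be the segment from the first pair to the second. Let $\Pi$ be the nearest-point projection onto $[0,1]$. By Schauder's theorem, the map
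$$(\tau,u)\mapsto\Big(\Pi\big(\tau+(\mathcal T_{L(\tau)}u)(0)-c\big),\ \mathcal T_{L(\tau)}u\Big)$$
has a fixed point in $[0,1]\times\mathcal K$.

The choice of $\ell'$ excludes $\tau=0$ and $\tau=1$, so $u(0)=c$. The strong maximum principle gives $u_x>0$ for $x>0$. Letting $\ell\to\infty$ and using compactness, we obtain $u_c$.

### Continuity

Compactness and uniqueness show that $c\mapsto u_c$ is continuous. By (Q3), on every horizontal and every vertical line respectively,
$$\int_0^\infty(H+u_x^2)\,dx=\mathbf e\sin\beta,\qquad\int_0^\infty(H+u_y^2)\,dy=\mathbf e\cos\beta . \tag{6.2}$$
By Fatou's lemma, $\sin\beta(c)$ and $\cos\beta(c)$ are both lower semicontinuous. Hence $\beta$ is continuous.

On the axes, the integrands in (6.2) are at least $\sqrt{2F(u)}\,|\nabla u|$. Therefore
$$\mathbf e\sin\beta\ge\int_c^1\sqrt{2F},\qquad\mathbf e\cos\beta\ge\int_{-1}^c\sqrt{2F}.$$
These inequalities give the limits as $c\to\mp1$. ∎

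## 7. Proof of Theorem C

Put $\sigma_2=\frac12$, $\sigma_1=\frac12e^{-20\pi}$ and $\delta=(\sigma_1/20)^2$. Define
$$\Lambda(t)=(t^2+\delta^2)^{1/4}-\delta^{1/2},\qquad F(t)=(1-t^2)^2\big(1-\tfrac12\Lambda(t)\big).$$
This is an even analytic double-well potential with $F(0)=1$. For $0\le t\le1$ we have $\sqrt t-\sqrt\delta\le\Lambda\le\sqrt t$ and $t\Lambda'\le\frac12\sqrt t$. Hence
$$1-F(t)\ge\tfrac12(\sqrt t-\sqrt\delta)\qquad(0\le t\le1), \tag{7.1}$$
$$1-F(t)\le2t^2+\tfrac12\sqrt t\le\sqrt t,\qquad t|F'(t)|\le4t^2+\tfrac14\sqrt t\le\sqrt t\qquad(0\le t\le\tfrac1{16}). \tag{7.2}$$

By uniqueness, $u_{-c}(x,y)=-u_c(y,x)$. So $\beta(-c)=\frac\pi2-\beta(c)$. In particular $\beta(0)=\frac\pi4$, and $u_0(H,\frac\pi2-\vartheta)=-u_0(H,\vartheta)$.

Suppose the theorem fails for this $F$. By Theorem B, we then have
$$\beta(c)<\pi/4\qquad\text{for all }c\in(0,1). \tag{7.3}$$
We show that (7.3) forces $u_c>u_0$ in hodograph coordinates, and then that this ordering is impossible for small $c$. Write $\sigma=1-H$.

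**Step 1: an estimate for $u_0$.** On $|\vartheta|\le\pi/4$, let $v=\frac1{16}\sigma^2\cos2\vartheta$. Then $\sqrt v\le\sigma/4$. By (7.2), $v$ is admissible, $\mu:=p^2/\sigma$ lies in $[\frac32,2]$, and $v|F'(v)|\le\sigma/4$. Since $F'(v)\le0$, formula (3.6) gives
$$p^3\mathcal N_F[v]\ge(-4+2\mu^2+4\mu-\mu)\,v\ge0 .$$
Both $v$ and $u_0$ vanish at $\vartheta=\pm\pi/4$ and tend to $0$ as $H\to1$. Also $u_0\to1$ as $H\to0$. Lemma 3 gives $u_0\ge v$. By antisymmetry, $u_0\le0$ for $\pi/4\le\vartheta\le\pi/2$.

For $|\vartheta|\le\pi/6$ and $\sigma\ge\sigma_1$, we have $u_0\ge\sigma^2/32$. Then (7.1) gives
$$1-F(u_0)\ge\tfrac12\big(\tfrac1{\sqrt{32}}-\tfrac1{20}\big)\sigma\ge\tfrac{\sigma}{16}.$$
Now $q_0^2=2\big(\sigma-(1-F(u_0))\big)$. Using the symmetries, we conclude that for $\sigma\ge\sigma_1$,
$$\frac{q_0^4}{4\sigma^2}\le1\ \text{ everywhere},\qquad\frac{q_0^4}{4\sigma^2}\le\Big(\frac{15}{16}\Big)^2<0.88\ \text{ where }\cos4\vartheta\ge-\tfrac12 . \tag{7.4}$$

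**Step 2: $u_c>u_0$ on $(0,F(c))\times S^1$ for every $c\in(0,1)$.** Let $G$ be the set of $c\in(0,1)$ for which this holds.

At $H=F(c)$ we have $F(u_0)>F(c)$, so $|u_0|<c$. Since $u_c\to c$ as $H\to F(c)$, the inequality $u_c>u_0$ always holds near that end of the cylinder.

By Theorem B and Lemma 1, $u_c(H,\vartheta)$ depends continuously on $c$, locally uniformly on the cylinder. The strong maximum principle for (3.7) then shows that $G$ is closed in $(0,1)$. It also shows that $u_c<u_0$ somewhere whenever $c\notin G$.

It remains to exclude a sequence $c_n\notin G$ converging to some $c\in G\cup\{1\}$. This will show that $G$ is open and nonempty. Put $\beta(1)=0$, and fix $\vartheta_1$ with
$$\pi/4<\vartheta_1<\pi/2-\beta(c).$$
By (7.3), (6.1) and (R), each component of $\{u_{c_n}<u_0\}$ in the quadrant meets both sides, and so crosses the line $\vartheta=\vartheta_1$. Thus there is $H_n\in(0,F(c_n))$ with
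$$u_{c_n}(H_n,\vartheta_1)<u_0(H_n,\vartheta_1)\le0 .$$
Pass to a subsequence with $H_n\to\bar H\in[0,F(c)]$. There are three cases.

*Case $0<\bar H<F(c)$.* Then $u_c\le u_0$ at $(\bar H,\vartheta_1)$, contrary to $c\in G$.

*Case $\bar H=F(c)>0$.* By the maximum principle, the supremum of $H$ outside any disc centred at $0$ is attained on its boundary. So the points of the plane corresponding to $(H_n,\vartheta_1)$ tend to $0$. Then $u_{c_n}(H_n,\vartheta_1)\to c>0$, a contradiction.

*Case $\bar H=0$.* By (6.1), for large $n$ the function $u_{c_n}(\cdot,\vartheta_1)$ vanishes at some $H_n'<H_n$. Centre $u_{c_n}$ at the corresponding point $(x_n,y_n)$. By (Q1), the translates converge to $g(x\cos\vartheta_1-y\sin\vartheta_1)$. This limit is not even about any vertical line, so $x_n\to\infty$. Applying (6.2) on the line $y=y_n$ and Fatou's lemma gives $\cos\vartheta_1\le\sin\beta(c)$. This contradicts the choice of $\vartheta_1$.

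Hence $G=(0,1)$.

**Step 3: oscillation.** On $\mathcal A=\{\sigma_1\le\sigma\le\sigma_2\}$, let
$$\eta=m(\sigma)\Big(1+\frac{\cos4\vartheta}{200}\Big),\qquad m(\sigma)=\sqrt\sigma\,\sin\Big(\frac1{20}\log\frac\sigma{\sigma_1}\Big).$$
The function $m$ is positive on $(\sigma_1,\sigma_2)$, vanishes at both endpoints, and satisfies $m''=-1.01\,m/(4\sigma^2)$. Thus
$$\eta_{\vartheta\vartheta}+\eta+q_0^4\eta_{HH}=m\Big[1-\frac{15}{200}\cos4\vartheta-1.01\,\frac{q_0^4}{4\sigma^2}\Big(1+\frac{\cos4\vartheta}{200}\Big)\Big].$$
We estimate the bracket by (7.4). Where $\cos4\vartheta\le-\frac12$, it is at least $1.0375-1.01$. Elsewhere it is at least $0.925-1.01\cdot0.88\cdot1.005$. Both numbers exceed $0.02$.

Let $s=S[u_c]-S[u_0]$, and let $a$ be the coefficient in (3.7). As $c\to0^+$, we have $1/a\to q_0^4$ uniformly on $\mathcal A$. So for small $c>0$,
$$a(\eta_{\vartheta\vartheta}+\eta)+\eta_{HH}\ge0\quad\text{on }\mathcal A .$$
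Multiply $(as)_{\vartheta\vartheta}+as+s_{HH}=0$ by $\eta$ and integrate by parts:
$$0=\iint_{\mathcal A}s\,\big[a(\eta_{\vartheta\vartheta}+\eta)+\eta_{HH}\big]+\int_{\sigma=\sigma_1}s\,\eta_\sigma\,d\vartheta-\int_{\sigma=\sigma_2}s\,\eta_\sigma\,d\vartheta .$$
By Step 2, $s>0$. Also $\eta_\sigma>0$ at $\sigma_1$ and $\eta_\sigma<0$ at $\sigma_2$. So the right side is positive, a contradiction.

Therefore (7.3) is false, and $\beta(c_*)=\pi/4$ for some $c_*\in(0,1)$. By symmetry, $\beta(-c_*)=\pi/4$ as well. ∎
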